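\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,mathtools,mathrsfs}
\usepackage[hidelinks]{hyperref}
\calclayout
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand\R{\mathbb R}
\newcommand\Id{\mathrm{Id}}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}

\title[Sharp range for inhomogeneous Navier-Stokes equations]{The sharp range of critical Besov spaces for inhomogeneous incompressible Navier-Stokes equations with bounded density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the three-dimensional inhomogeneous incompressible Navier-Stokes equations with a density that is only bounded above and below. Small velocities in $\dot B^{3/p-1}_{p,r}$ generate unique global solutions whenever $p\le p_*=12/(6-\sqrt2)=2.6167\ldots$, and for $r=1$ the Lipschitz seminorm of the velocity is integrable over all times. This was known for $p\le2$. The exponent $p_*$ is optimal: for every $p>p_*$ there is a density for which the solution map is discontinuous at zero velocity, even with values in $\dot B^{-1}_{\infty,\infty}$. In particular, Kato's $L^3$ well-posedness theorem does not extend to arbitrary bounded densities. Both results come from the fact that, at large scales, the pressure in the Stokes resolvent problem obeys a scalar elliptic equation with complex coefficients.
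\end{abstract}

\maketitle

\section{Introduction}

The density of an incompressible mixture is carried by the flow, and the deformation caused by the flow is measured by the time integral of $\|\nabla u\|_\infty$. We determine which critical Besov norms of the initial velocity control this integral for the system
\begin{equation}\label{INS}
\left\{\begin{aligned}
&\partial_t\rho+u\cdot\nabla\rho=0,\\
&\rho(\partial_tu+u\cdot\nabla u)-\Delta u+\nabla P=0,\qquad \divg u=0,\\
&(\rho,u)|_{t=0}=(\rho_0,u_0)
\end{aligned}\right.
\end{equation}
in $(0,\infty)\times\R^3$. The unknowns are the density $\rho$, the velocity $u$ and the pressure $P$. Our only hypothesis on the initial density is that, for some $m\in(0,1]$,
\begin{equation}\label{bounds}
m\le\rho_0\le 1/m\quad\text{a.e.}
\end{equation}

Both \eqref{INS} and \eqref{bounds} are preserved when $(\rho,u,P)(t,x)$ is replaced by $(\rho,\mu u,\mu^2P)(\mu^2t,\mu x)$. The spaces $\dot B^{3/p-1}_{p,r}$, which increase with $p$, are critical for this scaling. If $\rho\equiv1$, small data in any of them with $p<\infty$ give global solutions, and
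\begin{equation}\label{Lip}
\int_0^\infty\|\nabla u(t)\|_\infty\,dt\lesssim\|u_0\|_{\dot B^{3/p-1}_{p,1}};
\end{equation}
see \cite[Chapter 5]{BCD}. Small data in $L^3$ \cite{Kato} or in $BMO^{-1}$ \cite{KT} also give global solutions. We show that the small data theory and \eqref{Lip} extend to all densities satisfying \eqref{bounds} if and only if
\[
p\le p_*:=\frac{3}{1+\sin^2(\pi/8)}=\frac{12}{6-\sqrt2}=2.6167\ldots
\]

We recall the closest earlier work. The critical theory of \eqref{INS} began with Danchin \cite{D03}, for densities close to a constant in a Besov space. Abidi, Gui and Zhang \cite{AGZ12,AGZ13} allowed large variations of the density, still with Besov regularity. Xu \cite{Xu} proved maximal $L^1$ regularity, hence \eqref{Lip} with $p=2$, and decay of the critical norm. He assumed \eqref{bounds}, $\rho_0-1\in\dot B^{3/2}_{2,1}$, and smallness of $u_0$ in terms of $m$ and of that norm.

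For densities without regularity there are two groups of results. In the first, $\|\rho_0-1\|_\infty$ is small. The range $1<p<3$ is then treated in \cite{HPZ,DW}, the range $3<p<\infty$ (for the initial momentum) in \cite{HSWZZ}, and a subspace of $BMO^{-1}$ in \cite{DV}. In the second, the variation of the density is arbitrary but $p=2$. After the subcritical result \cite{PZZ}, Zhang \cite{Z20} constructed global solutions for small data in $\dot B^{1/2}_{2,1}$, and Danchin and Wang \cite{DW} proved their uniqueness and \eqref{Lip}. Hao, Shao, Wei and Zhang \cite{HSWZ} treated $\dot H^{1/2}$. Abidi, Gui and Zhang \cite{AGZ24} needed smallness only in $\dot B^{1/2}_{2,\infty}$. Hao, Shao, Wei, Zhang and Zhang \cite{HSWZZ} treated all small data in $\dot B^{1/2}_{2,\infty}$, even with vacuum. The recent work \cite{HNSWZZ} gives local solutions for $u_0\in L^2\cap VMO^{-1}$ and $\rho_0\in C^1$; its global result requires a $C^2$ density close to a constant. We know of no earlier result, positive or negative, for $p>2$ under \eqref{bounds} alone.

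\subsection{Main results}
Throughout the paper,
\[
s=\sin^2\frac\pi8=\frac3{p_*}-1=0.1464\ldots,\qquad \gamma=\frac12-s=\frac{\sqrt2}4 .
\]
Let $M\supset L^{p_*}$ be the Morrey space with norm
\[
\|f\|_M=\sup_{x_0\in\R^3,\ \ell>0}\ell^{-\gamma}\|f\|_{L^2(B(x_0,\ell))}.
\]
For $r\in[1,\infty]$, let $N_r$ consist of the $f\in\mathscr S'$ such that $e^{t\Delta}f\to0$ in $\mathscr S'$ as $t\to\infty$ and
\[
\|f\|_{N_r}:=\big\|t^{(1-s)/2}\|\nabla e^{t\Delta}f\|_M\big\|_{L^r(\R_+,dt/t)}<\infty .
\]
These are critical Besov-Morrey spaces of Kozono and Yamazaki \cite{KY}. Such spaces were used for \eqref{INS} in \cite{FM}, with a Besov-Morrey hypothesis on the density. The heat characterization of Besov norms gives
\begin{equation}\label{embed}
\dot B^{3/p-1}_{p,r}\hookrightarrow\dot B^{s}_{p_*,r}\hookrightarrow N_r\hookrightarrow N_\infty,\qquad 1\le p\le p_* .
\end{equation}

\begin{definition}
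A \emph{strong solution} on $(0,T)$ is a triple $(\rho,u,\nabla P)$ such that $m\le\rho\le1/m$, the equation $\partial_t\rho+\divg(\rho u)=0$ holds weakly with datum $\rho_0$, the second line of \eqref{INS} holds a.e., and the functions
\begin{align*}
[u](t)&:=\sqrt t\,\|u(t)\|_\infty+t\|\nabla u(t)\|_\infty+t\sup_{x_0}\|\nabla^2u(t)\|_{L^3(B(x_0,\sqrt t))},\\
\mathcal E(t)&:=t^{-s/2}\big(\|u(t)-u_0\|_M+\sqrt t\,\|\nabla u(t)\|_M+t\|(\partial_tu,\nabla^2u,\nabla P)(t)\|_M\big)
\end{align*}
belong to $L^\infty(0,T)$.
\end{definition}

\begin{theorem}\label{main}
There are positive constants $\varepsilon_0,\eta,C$, depending only on $m$, with the following property. Let $\rho_0$ satisfy \eqref{bounds}, let $1\le r\le\infty$, and let $u_0\in N_r$ be divergence free.

{\rm(i)} If $r<\infty$, then for some $T>0$ the system \eqref{INS} has exactly one strong solution on $(0,T)$ with $[u]\le\eta$.

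{\rm(ii)} If $\|u_0\|_{N_\infty}\le\varepsilon_0$, then \eqref{INS} has exactly one strong solution on $(0,\infty)$ with $[u]\le\eta$. It satisfies
\begin{equation}\label{mainest}
\sup_{t>0}\|u(t)\|_{N_r}+\big\|[u]+\mathcal E\big\|_{L^r(\R_+,dt/t)}\le C\|u_0\|_{N_r},
\end{equation}
and $\|u(t)\|_{N_r}\to0$ as $t\to\infty$ if $r<\infty$. In particular, for $r=1$,
\[
\int_0^\infty\Big(\|\nabla u\|_\infty+t^{-s/2}\|(\partial_tu,\nabla^2u,\nabla P)\|_M\Big)dt\le C\|u_0\|_{N_1}.
\]
\end{theorem}

\begin{remark}
By \eqref{embed}, the theorem applies to $\dot B^{3/p-1}_{p,r}$ and gives \eqref{Lip} for all $p\le p_*$, including the endpoint. For example, let $0\ne\phi\in\mathscr S$ and $s<\alpha<\frac12$. As $\epsilon\to0$, the field $\epsilon^\alpha\cos(x_3/\epsilon)(\partial_2\phi,-\partial_1\phi,0)$ tends to zero in $N_1$ and to infinity in $\dot B^{1/2}_{2,\infty}$.
\end{remark}

\begin{remark}
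Compared with \cite{Xu}, the density has no regularity, and second derivatives of $u$ are measured in a time-weighted Morrey norm in place of $L^1(\dot B^{1/2}_{2,1})$. Unlike the result for $p=2$ in \cite{HSWZZ}, ours does not allow vacuum.
\end{remark}

The second theorem shows that $p_*$ cannot be increased. Its initial velocities are smooth and compactly supported, so the solution is the classical $H^1$ solution of Lemma \ref{local}.

\begin{theorem}\label{sharp}
Let $p>p_*$. There exist $m,c>0$, a density $\rho_0$ satisfying \eqref{bounds}, divergence-free fields $u_{0,n}\in C_c^\infty(\R^3)$ with
\[
\|u_{0,n}\|_{\dot B^{3/p-1}_{p,1}}+\|u_{0,n}\|_3\longrightarrow0,
\]
and times $t_n>0$, such that the $H^1$ solution with data $(\rho_0,u_{0,n})$ exists on $[0,t_n]$ and
\begin{equation}\label{growth}
\|u_n(t_n)\|_{\dot B^{-1}_{\infty,\infty}}\ge c,\qquad\int_0^{t_n}\|\nabla u_n\|_\infty\,dt\ge c,\qquad\sqrt{t_n}\,\|u_n(t_n)\|_\infty\to\infty .
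\end{equation}
Either of the following can be arranged in addition:

{\rm(a)} $\rho_0$ is smooth, with bounded derivatives of all orders, and $t_n=n$;

{\rm(b)} $\rho_0=1$ outside the unit ball, and $t_n\to0$.
\end{theorem}

\begin{remark}
The momenta $\rho_0u_{0,n}$ also tend to zero in $L^3$, hence in $BMO^{-1}$ and in $\dot B^{3/q-1}_{q,\infty}$ for $q>3$. So the smallness of $\|\rho_0-1\|_\infty$ cannot be removed from the estimates for $p>p_*$ in \cite{DW,HSWZZ}. The theorem asserts instability, not blow-up. We do not determine the best exponent for a fixed value of $m$.
\end{remark}

\subsection{Strategy of the proof}

\subsubsection{Elliptic estimates}
Freeze the density and consider the resolvent problem
\begin{equation}\label{res}
\lambda\rho(x)u-\Delta u+\nabla P=f,\qquad\divg u=0,
\end{equation}
with $|\lambda|=1$ and $\re\lambda\ge0$. We need to know how much energy a source at distance $R\gg1$ can send into a unit ball. At large scales \eqref{res} behaves like Darcy's law, so that $P$ solves a scalar elliptic equation. As in the homogenization of unsteady Stokes flow \cite{Al}, the coefficients are complex. Inertia and viscosity contribute phases that differ by $\arg\lambda$, hence by at most $\pi/2$.

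The equation can therefore be tested with $|P|^{q-2}P$ when $1-2/q<\cos(\pi/4)$. This is the $p$-ellipticity argument of \cite{CM,CD,DP}, and it yields the factor $R^{-\gamma}$ with $2\gamma=\cos(\pi/4)$. We transfer it to \eqref{res} by the compactness method of Avellaneda and Lin \cite{AL} and a div-curl argument. A small gain depending on $m$ gives the endpoint.

\subsubsection{Maximal regularity for the Stokes system}
The resulting resolvent bounds give maximal regularity in weighted $L^2$ spaces. On time intervals $(a,Ka)$, a transported density is treated by perturbation in Lagrangian coordinates, following \cite{DM12,Xu}. The adjoint problem links these intervals, and gives both the a priori bound and uniqueness. Estimates for the material derivative, and control of the difference of two densities in a negative norm, are adapted from \cite{Hoff,DW,HSWZ,HSWZZ}.

\subsubsection{A growing mode}
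Elliptic equations with complex coefficients can have irregular solutions \cite{Fr}. A related fact is that a passive resistor-capacitor network can amplify a voltage \cite{Ep}. We realize the two extreme phases by layered densities, and arrange the layers along two families of logarithmic spirals. This produces a pressure that decays almost like $|x|^{-s}$. From it we obtain an eigenfunction of the Stokes operator in $L^p$, $p>p_*$, whose eigenvalue has positive real part. The step to nonlinear instability follows the usual scheme (see, e.g., \cite{Gr}). It closes because the quadratic terms belong to $L^2$, where the energy inequality prevents growth.

\medskip
\noindent{\bf Organization of the paper:} Section \ref{prelim} collects the tools. Section \ref{stokes} contains the linear theory. Theorem \ref{main} is proved in Section \ref{wp} and Theorem \ref{sharp} in Section \ref{instab}.

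\medskip
\noindent{\bf Notations:} We write $\|\cdot\|_p$ for the $L^p$ norm and $B_R=B(0,R)$. The Helmholtz projections are $\mathcal Q=\nabla\Delta^{-1}\divg$ and $\mathcal P=\Id-\mathcal Q$. The dot product of complex vectors is bilinear. We set $\dot u=\partial_tu+u\cdot\nabla u$. In Sections \ref{stokes} and \ref{wp}, constants depend only on $m$ unless otherwise indicated.

\section{Preliminaries}\label{prelim}

\subsection{Weighted spaces}
For $|\sigma|<\frac12$, $x_0\in\R^3$ and $\ell>0$, put
\[
w(x)=\big(1+|x-x_0|^2/\ell^2\big)^{-\sigma/2},\qquad\|f\|_w=\|wf\|_2 .
\]
Let $L^2_w$ and $H^k_w$ be the associated spaces. All constants will be independent of $x_0$ and $\ell$.

Since $w^2$ is an $A_2$ weight, the Riesz transforms, $\mathcal P$ and $\mathcal Q$ are bounded on $L^2_w$ \cite[Chapter V]{St}. By the mean value property, $L^2_w$ contains no nonzero harmonic function. Thus $\mathcal P$ fixes the divergence-free fields in $L^2_w$ and annihilates the gradients. It follows that gradients in $L^2_w$ are orthogonal to divergence-free fields in $L^2_{1/w}$. Summing over dyadic annuli gives
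\begin{equation}\label{wM}
\|f\|_{L^2(B(x_0,\ell))}\lesssim\|f\|_w\lesssim\ell^\gamma\|f\|_M\qquad\text{if }\sigma>\gamma .
\end{equation}

The weight is comparable to a constant on each ball of radius $\ell$. For $\ell\ge1$, multiplication by $w$ is an isomorphism from $H^k_w$ onto $H^k$. Hence
\[
E_w(I):=H^1(I;L^2_w)\cap L^2(I;H^2_w)\hookrightarrow C(\bar I;H^1_w),
\]
and Sobolev's inequality on unit balls gives
\begin{equation}\label{prod}
\|fg\|_w\lesssim\sup_y\|f\|_{L^3(B(y,1))}\|g\|_{H^1_w}.
\end{equation}

\begin{lemma}\label{schur}
Let $\mathcal T$ be bounded on $L^2$ and symmetric for the pairing $\int f\cdot g$. Suppose that
$\|\mathcal Tf\|_{L^2(B(x_0,r))}\lesssim(r/R)^\alpha\|f\|_2$
whenever $1\le r\le R$ and $f=0$ on $B(x_0,R)$. Then $\mathcal T$ is bounded on $L^2_w$ for $|\sigma|<\alpha$ and $\ell\ge1$.
\end{lemma}
\begin{proof}
Let $A_0=B(x_0,\ell)$ and $A_j=B(x_0,2^j\ell)\setminus B(x_0,2^{j-1}\ell)$. The hypothesis gives $\|1_{A_j}\mathcal T1_{A_k}\|\lesssim2^{-\alpha|j-k|}$ for $j\le k$, and symmetry gives it for $j>k$. Since $w\simeq2^{-j\sigma}$ on $A_j$, Young's inequality for sequences applies.
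\end{proof}

\subsection{Elliptic operators of divergence form}
\begin{lemma}\label{elliptic}
Let $m\le b\le1/m$, $|\sigma|<\frac12$ and $\ell\ge1$. If $\nabla P,F\in L^2_w$ and $\divg(b\nabla P)=\divg F$, then $\|\nabla P\|_w\le C(m,\sigma)\|F\|_w$.
\end{lemma}
\begin{proof}
For $G\in L^2$, let $\mathcal TG=\nabla\pi\in L^2$ solve $\divg(b\nabla\pi)=\divg G$. Suppose that $G=0$ on $B(x_0,R)$, and normalize $\pi$ to have mean zero there. For $r\le R/4$, Caccioppoli's inequality, De Giorgi's local bound and Poincar\'e's inequality give
\[
\|\nabla\pi\|_{L^2(B(x_0,r))}\lesssim r^{1/2}\sup_{B(x_0,R/2)}|\pi|\lesssim r^{1/2}R^{-3/2}\|\pi\|_{L^2(B(x_0,R))}\lesssim(r/R)^{1/2}\|G\|_2 .
\]
By Lemma \ref{schur}, $\mathcal T$ is bounded on $L^2_{1/w}$. For $G\in L^2_{1/w}$, orthogonality gives $\int\nabla P\cdot G=\int b\nabla P\cdot\mathcal TG=\int F\cdot\mathcal TG$. The claim follows by duality.
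\end{proof}

\subsection{Besov-Morrey spaces}
For $u_0\in N_\infty$ we write $U(t)=e^{t\Delta}u_0$ and
\[
h(t)=t^{\frac{1-s}2}\|\nabla U(t)\|_M,\qquad\tilde h(t)=\int_0^\infty\min\Big\{\Big(\frac\tau t\Big)^{s/4},\Big(\frac t\tau\Big)^{1/2}\Big\}h(\tau)\frac{d\tau}\tau .
\]
By Young's inequality on $(\R_+,dt/t)$,
\begin{equation}\label{envelope}
\|\tilde h\|_{L^\infty}+\|\tilde h\|_{L^r(dt/t)}\lesssim\|u_0\|_{N_r}.
\end{equation}
If $u_0\in N_r$ with $r<\infty$, then $\tilde h(t)\to0$ as $t\to0$ and as $t\to\infty$.

Convolution with an $L^1$ function is bounded on $M$. So $\|\nabla U(t)\|_M$ is nonincreasing, and
\begin{equation}\label{heat1}
t^{(k-s)/2}\|\nabla^kU(t)\|_M\le C_kh(t/2)\le C_k'\tilde h(t),\qquad k\ge1 .
\end{equation}
Covering $\R^3$ by balls of radius $\sqrt t$ also gives $\|\Delta U(t)\|_\infty\lesssim t^{-3/2}h(t/2)$. Integrating $\partial_tU=\Delta U$ over $(0,t)$ and over $(t,\infty)$, we get
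\begin{equation}\label{heat2}
t^{-s/2}\|U(t)-u_0\|_M+\sqrt t\,\|U(t)\|_\infty\lesssim\tilde h(t).
\end{equation}

\begin{lemma}\label{approx}
Let $u_0\in N_\infty$ be divergence free. There are divergence-free $u_0^n\in C_c^\infty$ that converge to $u_0$ in $\mathscr D'$ and whose functions $h_n$ satisfy $h_n\le2h+1/n$.
\end{lemma}
\begin{proof}
The field $\psi=\int_{1/n}^n\curl U\,dt$ belongs to $M$ together with all its derivatives, and $\curl\psi=U(1/n)-U(n)$. Let $\chi\in C_c^\infty$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B_1$. Put $\chi_R=\chi(\cdot/R)$ and
\[
u_0^n=\curl(\chi_R\psi)=\chi_R\curl\psi+\nabla\chi_R\times\psi .
\]
The commutator $[\nabla e^{t\Delta},\chi_R]$ has norm $O(\min\{R^{-1},t^{-1/2}\})$ on $M$. Hence, for $R\ge1$,
\[
\|\nabla e^{t\Delta}u_0^n-\chi_R\nabla e^{t\Delta}\curl\psi\|_M\le C_\psi\min\{R^{-1},t^{-1/2}\}.
\]
Thus $h_n\le2h+C_\psi R^{-s}$, and we take $R\ge n$ large.
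\end{proof}

\subsection{Finite energy solutions}
We use the classical local theory in the following form; see \cite{LS,DM13,PZZ}.

\begin{lemma}\label{local}
Let $\rho_0$ satisfy \eqref{bounds} and let $u_0\in H^1$ be divergence free. Then \eqref{INS} has a unique maximal solution, called the $H^1$ solution, such that for every $T$ below its lifespan $T^*$,
\[
u\in C([0,T];H^1),\quad\partial_tu,\nabla^2u,\nabla P\in L^2(0,T;L^2),\quad\nabla u\in L^1(0,T;L^\infty).
\]
If $T^*<\infty$, then $\|\nabla u(t)\|_2$ and $\|u(t)\|_\infty$ are unbounded as $t\to T^*$. If $\rho_0\in C_b^\infty$ and $u_0\in C_c^\infty$, then $\rho\in C_b^\infty([0,T]\times\R^3)$ and $u,\nabla P\in C^\infty([0,T];H^k)$ for all $k$.
\end{lemma}

The criterion involving $\|u\|_\infty$ comes from $\frac d{dt}\|\nabla u\|_2^2\lesssim\|u\|_\infty^2\|\nabla u\|_2^2$. The last sentence is the usual persistence of regularity under the bound $\nabla u\in L^1(L^\infty)$.

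\section{Weighted maximal regularity for the Stokes system}\label{stokes}

\subsection{Elliptic estimates}
The exponent $\gamma$ comes from the following proposition.

\begin{proposition}\label{decay}
There is $\gamma_1=\gamma_1(m)\in(\gamma,\frac12)$ with the following property. Let $m\le\rho\le1/m$, $|\lambda|=1$ and $\re\lambda\ge0$. If $(u,P)\in H^1(B_R)\times L^2(B_R)$ solves \eqref{res} in $B_R$ with $f=0$, then $\mathcal D(r)=\int_{B_r}(\rho|u|^2+|\nabla u|^2)$ satisfies
\[
\mathcal D(r)\lesssim(r/R)^{2\gamma_1}\mathcal D(R),\qquad1\le r\le R .
\]
\end{proposition}

\begin{proof}
By conjugation we may assume that $\arg\lambda\in[0,\pi/2]$.

\emph{Step 1: limits as $R\to\infty$.} Take a sequence of nonzero solutions in balls of radii $1/\epsilon_n\to\infty$. After rescaling and normalizing, we have in $B_1$
\begin{equation}\label{resc}
\lambda_n\rho_nu_n-\epsilon_n^2\Delta u_n+\nabla P_n=0,\qquad\divg u_n=0,
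\end{equation}
with $\int_{B_1}(\rho_n|u_n|^2+\epsilon_n^2|\nabla u_n|^2)=1$ and $\int_{B_1}P_n=0$. Along a subsequence, $\lambda_n\to\lambda=e^{i\omega}$, and $u_n\rightharpoonup u$, $\rho_nu_n\rightharpoonup j$ in $L^2$. We may also assume that, as measures in $B_1$,
\begin{gather*}
\rho_n|u_n|^2\rightharpoonup\mu_1,\qquad\epsilon_n^2|\nabla u_n|^2\rightharpoonup\mu_2,\\
\rho_nu_n\cdot u_n\rightharpoonup\nu_1,\qquad\epsilon_n^2\nabla u_n:\nabla u_n\rightharpoonup\nu_2 .
\end{gather*}
Clearly $|\nu_i|\le\mu_i$. By \eqref{resc}, $\nabla P_n\to-\lambda j$ strongly in $H^{-1}(B_1)$. Ne\v cas' inequality then gives $P_n\to P$ strongly in $L^2(B_1)$, where $\nabla P=-\lambda j$. In particular $\|P\|_{H^1(B_1)}\lesssim1$.

Test \eqref{resc} with $\phi\bar u_n$ and with $\phi u_n$, where $\phi\in C_c^\infty(B_1)$. The viscous terms containing $\nabla\phi$ are $O(\epsilon_n)$, and the pressure terms converge. We obtain
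\[
H:=-\nabla P\cdot\bar u=\lambda\mu_1+\mu_2,\qquad S:=-\nabla P\cdot u=\lambda\nu_1+\nu_2 .
\]
With $e=\mu_1+\mu_2$ we have $\re(e^{-i\omega/2}H)=\cos(\omega/2)\,e$. So all four measures are $L^1$ functions. Weak lower semicontinuity gives, almost everywhere and for all $z\in\mathbb C$ with $|z|=1$,
\begin{equation}\label{lsc}
m|u|^2\le\mu_1,\qquad m|\nabla P|^2\le\mu_1,\qquad m|\bar u-zu|^2\le2\big(\mu_1-\re(z\nu_1)\big).
\end{equation}
It follows that $e\le\sqrt2|H|\le\sqrt2\mu_1/m$.

\emph{Step 2: a pointwise inequality.} We claim that there are $k\in(1/\sqrt2,3/4]$ and $c>0$, depending only on $m$, and a constant angle $\theta$, such that
\begin{equation}\label{pell}
\re(e^{-i\theta}H)\ge k|S|+ce\quad\text{a.e.}
\end{equation}
Since $|S|\le e$, it is enough to prove this with $k=1/\sqrt2$. If $\omega\le\pi/3$, take $\theta=\omega/2$. Otherwise take $\theta=\omega/2+\alpha$ with $\alpha>0$ small, so that
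\[
\re(e^{-i\theta}H)=\cos\alpha\cos\tfrac\omega2\;e+\sin\alpha\sin\tfrac\omega2\;(\mu_1-\mu_2).
\]
Where $\mu_2\le e/4$, this is at least $(\frac{\cos\alpha}{\sqrt2}+\frac{\sin\alpha}4)e$, which suffices.

Where $\mu_2>e/4$, we have $|H|^2\le e^2-\mu_1\mu_2\le(1-m/6)e^2$. Put $d=\mu_1-|\nu_1|$ and choose $z$ with $z\nu_1=|\nu_1|$. Then $|S|\le e-d$. Also, by \eqref{lsc},
\[
|S|\le|H|+|\nabla P|\,|\bar u-zu|\le(1-m/12)e+\sqrt{2de}/m .
\]
Let $c_1=m^4/1152$. Using the first bound if $d\ge c_1e$ and the second otherwise, we get $|S|\le(1-c_1)e$. Therefore
\[
\re(e^{-i\theta}H)-\frac{|S|}{\sqrt2}\ge\Big(\frac{\cos\alpha-1+c_1}{\sqrt2}-\sin\alpha\Big)e .
\]
A small $\alpha=\alpha(m)$ now gives \eqref{pell}.

\emph{Step 3: decay of the limit.} Let $2\le q\le q_1:=2/(1-k)$, and note that $6<q_1\le8$. Put $G=\min\{|P|,L\}^{q-2}$, where $L>0$. On $\{0<|P|<L\}$,
\[
-\bar u\cdot\nabla(GP)=\frac q2\,G\Big(H+\Big(1-\frac2q\Big)\frac P{\bar P}\,\bar S\Big).
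\]
Almost everywhere else the left side equals $GH$. In both cases \eqref{pell} gives $\re(-e^{-i\theta}\bar u\cdot\nabla(GP))\ge cGe$. Test $\divg\bar u=0$ with $\chi^2GP$, where $\chi\in C_c^\infty(B_1)$ is real. Using $|u|^2\le e/m$ and letting $L\to\infty$, we find
\begin{equation}\label{cacc}
\int\chi^2|P|^{q-2}e\lesssim\int|\nabla\chi|^2|P|^q .
\end{equation}
Since $m|\nabla P|^2\le e$, Sobolev's inequality applied to $\chi|P|^{q/2}$ improves a local $L^q$ bound on $P$ to a local $L^{3q}$ bound. Taking $q=6$ and then $q=q_1$ gives $\|P\|_{L^{3q_1}(B_{1/2})}\lesssim1$. By \eqref{cacc} with $q=2$ and H\"older's inequality,
\begin{equation}\label{limdecay}
\int_{B_\kappa}e\lesssim\kappa^{-2}\int_{B_{2\kappa}}|P|^2\lesssim\kappa^{1-2/q_1}=\kappa^k,\qquad0<\kappa\le\tfrac14 .
\end{equation}

\emph{Step 4: iteration.} Choose $\gamma_1$ with $2\gamma<2\gamma_1<k$. Fix $\kappa=\kappa(m)$ so small that \eqref{limdecay} implies $\int_{B_\kappa}e<\kappa^{2\gamma_1}$. Then there is $R_0=R_0(m)$ such that every solution with $R\ge R_0$ satisfies $\mathcal D(\kappa R)\le\kappa^{2\gamma_1}\mathcal D(R)$. Otherwise Step 1 would produce a limit with $\int_{B_\kappa}e\ge\kappa^{2\gamma_1}$. Iterating this inequality proves the proposition.
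\end{proof}

Fix $\gamma_0\in(\gamma,\gamma_1)$. In the rest of this section, $\sigma=\pm\gamma_0$.

Let $\re\lambda\ge0$, $\lambda\ne0$ and $f\in L^2$. The Lax-Milgram theorem gives a unique solution $u=\mathcal R_\lambda f\in H^1$ of \eqref{res}, and $\mathcal R_\lambda$ is symmetric for the bilinear pairing. If $|\lambda|=1$, then $\|u\|_{H^1}\lesssim\|f\|_2$, and Proposition \ref{decay} and Lemma \ref{schur} show that $\mathcal R_\lambda$ is bounded on $L^2_w$. Moreover $\Delta u=\mathcal P(\lambda\rho u-f)$ and $\nabla P=\mathcal Q(f-\lambda\rho u)$. After rescaling, we conclude that
\begin{equation}\label{resest}
\|(\lambda u,\nabla^2u,\nabla P)\|_w\lesssim\|f\|_w\qquad\text{if }\re\lambda\ge0\text{ and }|\lambda|\ell^2\ge1 .
\end{equation}
Taking $\ell=1$, $\sigma=\gamma_0$ and all $x_0$, and using \eqref{wM}, we get
\begin{equation}\label{resinf}
\|\mathcal R_\lambda f\|_\infty\lesssim\|f\|_M\lesssim\|f\|_{p_*}\qquad\text{if }\re\lambda\ge0\text{ and }|\lambda|=1 .
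\end{equation}

\subsection{Transported densities}
Let $m\le\rho\le1/m$, $\divg v=0$ and $\partial_t\rho+\divg(\rho v)=0$. With $D_t=\partial_t+v\cdot\nabla$, consider the system
\begin{equation}\label{fwd}
\rho D_tz-\Delta z+\nabla\Pi=f,\qquad\divg z=0,
\end{equation}
and its adjoint
\begin{equation}\label{bwd}
-\rho D_t\varphi-\Delta\varphi+\nabla\pi=g,\qquad\divg\varphi=0 .
\end{equation}
A solution in $E_w(I)$ is understood to have its pressure gradient in $L^2(I;L^2_w)$. If $v$ is bounded, $z\in E_w(I)$ and $\varphi\in E_{1/w}(I)$, then $z\cdot\varphi\in W^{1,1}(I\times\R^3)$ may be used to test the continuity equation. This gives
\begin{equation}\label{dual}
\frac d{dt}\int\rho\,z\cdot\varphi\,dx=\int(f\cdot\varphi-g\cdot z)\,dx .
\end{equation}

\begin{theorem}\label{mr}
There is $C_0=C_0(m)$, and for each $K>1$ there is $\eta_K\in(0,\frac14]$ depending on $K$ and $m$, with the following property. Let $I=(a,b)$ with $0<a<b\le Ka$, let $\ell\ge\sqrt b$, and assume that $[v]\le\eta_K$ on $I$. For every $f\in L^2(I;L^2_w)$, the system \eqref{fwd} has a unique solution $z\in E_w(I)$ with $z(a)=0$, and
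\[
b^{-1/2}\sup_I\|z\|_w+\|(D_tz,\nabla^2z,\nabla\Pi)\|_{L^2(I;L^2_w)}\le C_0\|f\|_{L^2(I;L^2_w)} .
\]
The same holds for \eqref{bwd} with $\varphi(b)=0$.
\end{theorem}

It is important below that $C_0$ does not depend on $K$.

\begin{proof}
By scaling we take $b=1$. Suppose first that $v=0$, so that $\rho=\rho(x)$. Extend $f$ by zero. By \eqref{resest}, $\lambda\mathcal R_\lambda$ and $\nabla^2\mathcal R_\lambda$ are bounded holomorphic families of operators on $L^2_w$ for $\re\lambda>1$. The Paley-Wiener and Plancherel theorems show that the inverse Laplace transform of $\mathcal R_\lambda\hat f(\lambda)$ vanishes for $t\le a$, solves \eqref{fwd}, and obeys the estimate. Reversing time solves \eqref{bwd}. Since both signs of $\sigma$ are allowed, uniqueness follows from \eqref{dual}.

In general, let $X(t,y)$ be the flow of $v$ with $X(a,y)=y$, and let $A=(DX)^{-1}$. The flow preserves volume, and $\rho(t,X)=\rho(a,y)$. Since $|X-y|\le2\eta_K$, we have $w\circ X\simeq w$. Differentiating $\partial_tX=v(t,X)$ twice and using Gronwall's lemma gives
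\begin{equation}\label{flow}
\|A-\Id\|_\infty+\|\partial_tA\|_\infty+\sup_y\|\nabla A\|_{L^3(B(y,1))}\le C_K\eta_K .
\end{equation}
We take $C_K\eta_K$ small. By \eqref{prod}, composition with $X$ then preserves the norms of $L^2_w$ and $H^2_w$ up to absolute constants. For $(\mathbf z,\boldsymbol\Pi,\mathbf f)=(z,\Pi,f)\circ X$, the system \eqref{fwd} is equivalent to
\begin{align*}
\rho(a,y)\partial_t\mathbf z-\Delta\mathbf z+\nabla\boldsymbol\Pi&=\mathbf f+\divg\big((AA^T-\Id)\nabla\mathbf z\big)+(\Id-A^T)\nabla\boldsymbol\Pi=:\mathbf f+\mathbf F,\\
\divg\mathbf z&=\divg\big((\Id-A)\mathbf z\big).
\end{align*}

Given any $(\mathbf z,\nabla\boldsymbol\Pi)\in E_w(I)\times L^2(I;L^2_w)$ with $\mathbf z(a)=0$, put $\mathbf q=\mathcal Q((\Id-A)\mathbf z)$. Piola's identity gives $\divg\mathbf q=\Tr((\Id-A)D\mathbf z)$. We estimate $\partial_t\mathbf q$ from the first formula and $\nabla^2\mathbf q$ from the second. By \eqref{flow} and \eqref{prod},
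\[
\|\mathbf q\|_{E_w}+\|\mathbf F\|_{L^2(L^2_w)}\lesssim C_K\eta_K\big(\|\mathbf z\|_{E_w}+\|\nabla\boldsymbol\Pi\|_{L^2(L^2_w)}\big).
\]
Let $(\mathbf y,\nabla\boldsymbol\Pi')$ solve the problem with $v=0$, density $\rho(a,\cdot)$ and source $\mathbf f+\mathbf F-\rho(a,\cdot)\partial_t\mathbf q+\Delta\mathbf q$. The affine map $(\mathbf z,\nabla\boldsymbol\Pi)\mapsto(\mathbf y+\mathbf q,\nabla\boldsymbol\Pi')$ has Lipschitz constant at most $\frac12$ once $C_K\eta_K$ is small in terms of $m$. Its fixed points are exactly the solutions, and the estimate follows. For \eqref{bwd} we start the flow at time $b$.
\end{proof}

\subsection{The adjoint problem near the initial time}
From now until the end of Section \ref{wp}, $\sigma=\gamma_0$. The next lemma fixes the constant $\eta$ of Theorem \ref{main}.

\begin{lemma}\label{adjoint}
There is $K=K(m)\ge32$ such that the following holds with $\eta=\eta_K$. Let $[v]\le\eta$ on $(0,t)$, let $\ell\ge\sqrt t$, and let $g\in L^2(0,t;L^2_{1/w})$ vanish on $(0,t/8)$. Then \eqref{bwd} has a solution with $\varphi(t)=0$ that belongs to $E_{1/w}((\tau,t))$ for all $\tau>0$ and satisfies
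\[
\|\varphi(\tau)\|_{1/w}+\sqrt\tau\,\|\nabla^2\varphi\|_{L^2(\tau/2,\tau;L^2_{1/w})}\lesssim(t/\tau)^{s/4}\sqrt t\,\|g\|_{L^2(L^2_{1/w})},\quad0<\tau\le t .
\]
\end{lemma}
\begin{proof}
Let $L\ge16$, $K=2L$ and $t_j=tL^{-j}$. Let $\chi_j(\tau)$ increase from $0$ to $1$ on $[t_{j+1}/2,t_{j+1}]$, with $|\chi_j'|\lesssim1/t_{j+1}$. Start with $g_0=g$. Given $g_j$, let $\varphi_j$ solve \eqref{bwd} on $(t_{j+1}/2,t_j)$ with source $g_j$ and $\varphi_j(t_j)=0$. Extend it by zero to later times, and put $g_{j+1}=\rho\chi_j'\varphi_j$.

Since $\chi_j=1$ on the support of $g_j$, the field $\chi_j\varphi_j$ solves \eqref{bwd} with source $g_j-g_{j+1}$. So the locally finite sum $\varphi=\sum_j\chi_j\varphi_j$ has source $g$. Put $G_j=\sqrt{t_j}\|g_j\|_{L^2(L^2_{1/w})}$. By Theorem \ref{mr},
\[
\sup\|\varphi_j\|_{1/w}+\sqrt{t_j}\,\|\nabla^2\varphi_j\|_{L^2(L^2_{1/w})}\le C_0G_j .
\]
Hence $G_{j+1}\le C_1G_j$, with $C_1$ independent of $L$. Choose $L$ so that $C_1\le L^{s/4}$. Then $G_j\le(t/t_j)^{s/4}G_0$, which gives the estimate.
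\end{proof}

\section{Local and global well-posedness}\label{wp}

\subsection{A priori estimates}
For the proof of uniqueness we also keep track of
\[
\mathcal A(t)=\sup_{x_0}\Big(t^{3/4}\|\dot u(t)\|_{L^2(B(x_0,\sqrt t))}+t^{5/4}\|\nabla\dot u(t)\|_{L^2(B(x_0,\sqrt t))}\Big).
\]

\begin{proposition}\label{apriori}
Consider the solution of Lemma \ref{local} with $\rho_0\in C_b^\infty$ and $u_0\in C_c^\infty$. If $t<T^*$ and $[u]\le\eta$ on $(0,t]$, then
\begin{equation}\label{pointwise}
[u](t)+\mathcal E(t)+\mathcal A(t)\lesssim\tilde h(t).
\end{equation}
\end{proposition}
\begin{proof}
All quantities are scale invariant, so let $t=1$. Fix $x_0$ and $\ell\ge1$, and put $\Lambda=\ell^\gamma\tilde h(1)$. We use Section \ref{stokes} with $v=u$.

\emph{Step 1: the velocity.} The field $z=u-U$ solves \eqref{fwd} with
\[
f=(1-\rho)\Delta U-\rho u\cdot\nabla U .
\]
By \eqref{wM} and \eqref{heat1}, $\|f(\tau)\|_w\lesssim\ell^\gamma\tau^{s/2-1}h(\tau/2)$. Integrate \eqref{dual} with $\varphi$ from Lemma \ref{adjoint}. The boundary term at time zero vanishes because $\|z(\tau)\|_w=O(\tau)$. Taking the supremum over $g$ gives
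\[
\|z\|_{L^2(1/8,1;L^2_w)}\lesssim\ell^\gamma\int_0^1\tau^{s/4}h(\tau/2)\frac{d\tau}\tau\lesssim\Lambda .
\]
Apply Theorem \ref{mr} to the product of $z$ and a cutoff in time. We get $\|z\|_{E_w((1/4,1))}\lesssim\Lambda$. With \eqref{heat1}, \eqref{heat2} and the equation, this yields
\begin{equation}\label{step1}
\|(z,u-u_0,\nabla u)(1)\|_w+\|(\nabla u,\nabla^2u,\partial_tu,\dot u,\nabla P)\|_{L^2(1/4,1;L^2_w)}\lesssim\Lambda .
\end{equation}

\emph{Step 2: the material derivative.} Applying $D_t$ to the momentum equation gives
\[
\rho D_t\dot u-\Delta\dot u+\nabla D_tP=F:=[D_t,\Delta]u-[D_t,\nabla]P,
\]
where $|F|\lesssim|\nabla u|(|\nabla^2u|+|\nabla P|)$. Let $q=\mathcal Q\dot u=\mathcal Q(u\cdot\nabla u)$. For divergence-free fields one has $\divg(a\cdot\nabla b)=\Tr(Da\,Db)=\divg(b\cdot\nabla a)$. Hence
\[
\divg q=\Tr\big((Du)^2\big),\qquad\partial_tq=2\mathcal Q(\partial_tu\cdot\nabla u).
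\]
Since $u$ and $\nabla u$ are bounded on $(1/4,1)$, \eqref{step1} gives
\[
\|q\|_{E_w((1/4,1))}+\|F\|_{L^2(1/4,1;L^2_w)}\lesssim\Lambda .
\]
The field $\dot u-q$ solves \eqref{fwd} with source $F-\rho D_tq+\Delta q$. Theorem \ref{mr}, with another cutoff in time, gives $\|\dot u\|_{E_w((1/2,1))}\lesssim\Lambda$. Using also $\Delta u=\mathcal P(\rho\dot u)$ and $\nabla P=-\mathcal Q(\rho\dot u)$, we obtain
\begin{equation}\label{step2}
\|(\dot u,\nabla\dot u,\partial_tu,\nabla^2u,\nabla P)(1)\|_w\lesssim\Lambda .
\end{equation}

\emph{Step 3: local norms at time $1$.} Take $\ell=1$ and let $x_0$ vary. Then \eqref{step2} bounds $\mathcal A(1)$ and $\|\dot u\|_{L^6(B(x_0,2))}$. The interior estimate for the stationary system $-\Delta u+\nabla P=-\rho\dot u$, $\divg u=0$, gives
\[
\|(\nabla^2u,\nabla P)\|_{L^6(B(x_0,1))}\lesssim\|\dot u\|_{L^6(B(x_0,2))}+\|(\nabla u,\nabla P)\|_{L^2(B(x_0,2))}\lesssim\tilde h(1).
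\]
By Sobolev's embedding, \eqref{step1}, \eqref{heat1} and \eqref{heat2}, we get $\|(z,u,\nabla u)\|_\infty\lesssim\tilde h(1)$. This bounds $[u](1)$.

It remains to bound the Morrey norms in $\mathcal E(1)$. Balls of radius $\ell\ge1$ are covered by \eqref{step1} and \eqref{step2}. For $\ell<1$ we use $\|f\|_{L^2(B(x_0,\ell))}\lesssim\ell\|f\|_{L^6(B(x_0,1))}$, together with \eqref{heat2} for the term $U-u_0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We prove existence and uniqueness on $(0,T)$, $T\le\infty$, under the single hypothesis
\begin{equation}\label{small}
\tilde h\le\varepsilon_1\quad\text{on }(0,T),
\end{equation}
where $\varepsilon_1=\varepsilon_1(m)$ is small. By \eqref{envelope} and the sentence after it, this covers both (i) and (ii).

\begin{proof}[Existence and asymptotics]
Mollify $\rho_0$, take $u_0^n$ from Lemma \ref{approx}, and let $(\rho^n,u^n)$ be the smooth solutions. We have $\tilde h_n\le2\tilde h+C/n$. The function $[u^n]$ is continuous and tends to zero as $t\to0$. For small $\varepsilon_1$ and large $n$, Proposition \ref{apriori} improves the bound $[u^n]\le\eta$ to $[u^n]\le\eta/2$. By Lemma \ref{local}, $u^n$ therefore exists on $[0,T)$, and it satisfies \eqref{pointwise} with $\tilde h_n$.

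Along a subsequence, $u^n\to u$ locally uniformly in $(0,T)\times\R^3$, and $\rho^n\rightharpoonup\rho$ weakly-$*$ in $L^\infty$. The derivatives that occur in \eqref{pointwise} converge weakly in $L^2_{loc}$. We pass to the limit in the conservative form of \eqref{INS}. The bound $|u^n|\le\eta t^{-1/2}$ preserves the initial condition for $\rho$. Since $u\in H^1_{loc}$ in space and time, $\partial_t(\rho u)+\divg(\rho u\otimes u)=\rho\dot u$. By lower semicontinuity, the limit satisfies $[u]\le\eta$ and \eqref{pointwise}. It is thus a strong solution.

For $z=u-U$ and $\tau>0$, \eqref{pointwise}, \eqref{heat1} and \eqref{heat2} give
\[
\|\nabla e^{\tau\Delta}z(t)\|_M\lesssim t^{s/2}\min\{t^{-1/2},\tau^{-1/2}\}\,\tilde h(t).
\]
Hence $\|z(t)\|_{N_r}\lesssim\tilde h(t)$. Also $\|U(t)\|_{N_r}\le\|u_0\|_{N_r}$. If $r<\infty$, then $\|U(t)\|_{N_r}\to0$ as $t\to\infty$ by dominated convergence. Together with \eqref{envelope}, this proves \eqref{mainest} and the decay statement.
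\end{proof}

\begin{proof}[Uniqueness]
Let $(\rho,u)$ be the solution just constructed, and let $(\rho',u')$ be a strong solution with the same data and $[u']\le\eta$. Put $z=u'-u$ and $\theta=\rho'-\rho$. Then $z$ solves \eqref{fwd} with coefficients $(\rho',u')$ and source
\[
f=-\theta\dot u-\rho'z\cdot\nabla u,\qquad\text{while}\qquad\partial_t\theta+\divg(\theta u+\rho'z)=0 .
\]
Fix a finite $T'<T$, and take $\ell=\sqrt{T'}$. By the definition of a strong solution, $z\in E_w((\tau,T'))$ for all $\tau>0$, and $\|z(t)\|_w=O(t^{s/2})$. Therefore
\[
Z:=\sup_{t\le T'}t^{-(1+s)/2}\|z\|_{L^2(t/2,t;L^2_w)}<\infty .
\]

We first estimate $\theta$. For $\phi\in C_c^\infty$ and $\tau\le T'$, let $\Phi$ be transported by $u$, with $\Phi(\tau)=\phi$. For $\tau'<\tau$,
\[
\int\theta(\tau)\phi=\int\theta(\tau')\Phi(\tau')+\int_{\tau'}^\tau\!\int\rho'z\cdot\nabla\Phi .
\]
Between times $\tau'$ and $\tau$, the flow of $u$ has Lipschitz constant at most $(\tau/\tau')^\eta$ and moves points by at most $\ell$. Moreover, $\theta(\tau')=\divg\int_0^{\tau'}(\rho u-\rho'u')$ is the divergence of a field of size $O(\sqrt{\tau'})$. As $\eta\le\frac14$, the first term on the right tends to zero with $\tau'$. Thus
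\begin{equation}\label{theta}
\Big|\int\theta(\tau)\phi\Big|\lesssim\|\nabla\phi\|_{1/w}\int_0^\tau\Big(\frac\tau{\tau'}\Big)^\eta\|z(\tau')\|_w\,d\tau'\lesssim Z\tau^{1+s/2}\|\nabla\phi\|_{1/w}.
\end{equation}

Now let $t\le T'$. Let $\varphi$ be given by Lemma \ref{adjoint} for $(\rho',u')$, with $\|g\|_{L^2(L^2_{1/w})}=1$. The product rule $H^1\cdot H^2\subset H^1$, used on balls of radius $\sqrt\tau$, and the bound $\mathcal A\lesssim\varepsilon_1$ give
\[
\|\nabla(\dot u\cdot\varphi)(\tau)\|_{1/w}\lesssim\varepsilon_1\tau^{-2}\big(\|\varphi(\tau)\|_{1/w}+\tau\|\nabla^2\varphi(\tau)\|_{1/w}\big).
\]
Since $\theta\dot u\in L^2_w$, truncation and mollification allow us to take $\phi=\dot u\cdot\varphi$ in \eqref{theta}. Using also $\tau\|\nabla u\|_\infty\lesssim\varepsilon_1$, we get
\[
\int_{\tau/2}^\tau\Big|\int f\cdot\varphi\,dx\Big|\,d\tau'\lesssim\varepsilon_1Z\,\tau^{s/2}(t/\tau)^{s/4}\sqrt t .
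\]
Sum over $\tau=2^{-j}t$, $j\ge0$, and integrate \eqref{dual}. The boundary term at time $\tau$ is $O(\tau^{s/4})$ and disappears. We obtain $|\iint g\cdot z|\lesssim\varepsilon_1Zt^{(1+s)/2}$, that is, $Z\lesssim\varepsilon_1Z$. For small $\varepsilon_1$ this forces $z=0$. Then $\theta=0$ by \eqref{theta}, and the pressure gradients agree.
\end{proof}

\section{Instability for $p>p_*$}\label{instab}

By the Besov embeddings it suffices to prove Theorem \ref{sharp} for $p\in(p_*,3)$. We fix such a $p$. Constants may now depend on $p$ and on the objects being constructed. The main step is the following proposition.

\begin{proposition}\label{eigen}
There exist $\rho_0\in C_b^\infty$ with $\inf\rho_0>0$, a number $\lambda$ with $\re\lambda>0$, and a complex field $V\ne0$, such that
\[
\lambda\rho_0V-\Delta V+\nabla\Pi_V=0,\qquad\divg V=0,
\]
and $V,\nabla\Pi_V\in W^{k,p}(\R^3)$ for every $k$.
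\end{proposition}

\subsection{Layered densities}
Let $\lambda=e^{i\omega}$ with $0<\omega<\pi/2$. For a smooth positive periodic function $\varrho$ on $\R$, let $W$ be the periodic solution of $\lambda\varrho W-W''=\lambda$. Denote the mean value by $\langle\cdot\rangle$, and put
\[
a=1/\langle\varrho\rangle,\qquad b=\langle W\rangle .
\]
Let $F$ and $G$ be periodic primitives of $W-b$ and $1-a\varrho$. For a real unit vector $n$ and $\xi\in\mathbb C^3$, set $A=b\,\Id+(a-b)n\otimes n$ and
\begin{equation}\label{layer}
u=A\xi+\curl\big(F(x\cdot n)\,\xi\times n\big),\qquad\pi=\lambda\big(-\xi\cdot x+(\xi\cdot n)G(x\cdot n)\big).
\end{equation}
Write $\xi_n=(\xi\cdot n)n$. Then $u=a\xi_n+W(x\cdot n)(\xi-\xi_n)$, and so
\begin{equation}\label{layereq}
\lambda\varrho(x\cdot n)u-\Delta u+\nabla\pi=0,\qquad\divg u=0 .
\end{equation}

\begin{lemma}\label{pairs}
The closure of the set of pairs $(a,b)$ obtained in this way contains $(0,1)$ and $(0,\lambda)$.
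\end{lemma}
\begin{proof}
Replacing $\varrho(y)$ by $\kappa^2\varrho(\kappa y)$ multiplies $(a,b)$ by $\kappa^{-2}$, so the set is a cone. Take $\varrho=\mu+L\chi$, where $\mu>0$ and $\chi$ is smooth, $2$-periodic, zero on $[0,1]$ and positive on $(1,2)$. Testing the equation with $\lambda^{-1/2}\bar W$ gives
\[
\int_0^2(\varrho|W|^2+|W'|^2)\le\sqrt2\int_0^2|W| .
\]
As $L\to\infty$, $W$ therefore converges weakly in $H^1$. Its limit vanishes on $[1,2]$, and on $(0,1)$ it solves $\lambda\mu W-W''=\lambda$ with zero boundary values. Thus $a\to0$ and
\[
b\to b_\mu=\frac1{2\mu}\Big(1-\frac{\tanh(\sqrt{\lambda\mu}/2)}{\sqrt{\lambda\mu}/2}\Big).
\]
Finally, $2\mu b_\mu\to1$ as $\mu\to\infty$, and $24b_\mu\to\lambda$ as $\mu\to0$.
\end{proof}

\subsection{A homogeneous solution of the effective equation}
We use the radius $r$, the longitude $\phi$ and the latitude $\vartheta$, with orthonormal frame $e_r,e_\phi,e_\vartheta$. For small $\epsilon>0$ define
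\[
\Omega_\pm=\{0<\pm\vartheta<\epsilon\},\qquad\Omega_0=\{|\vartheta|>\epsilon\},\qquad n_\pm=\frac{\gamma e_r\mp e_\phi}{\sqrt{1+\gamma^2}} .
\]
Given two profiles $\varrho_\pm$ with pairs $(a_\pm,b_\pm)$, put
\[
A(x)=\epsilon^2\,\Id\ \text{ in }\Omega_0,\qquad A(x)=b_\pm\Id+(a_\pm-b_\pm)n_\pm\otimes n_\pm\ \text{ in }\Omega_\pm .
\]

\begin{lemma}\label{singular}
One can choose $\omega$, $\varrho_\pm$, $\epsilon$, and $\nu\in\mathbb C$ arbitrarily close to $-s$, so that $\divg(A\nabla P)=0$ has a solution $P=r^\nu e^{i\phi}\Phi(\vartheta)$ in $\mathscr D'(\R^3)$. Away from the origin, $P$ is continuous, and it is smooth on the closure of each of $\Omega_0,\Omega_+,\Omega_-$. It does not vanish identically in $\Omega_0$.
\end{lemma}
\begin{proof}
We have
\[
\nabla P=r^{\nu-1}e^{i\phi}\Big(\nu\Phi e_r+\frac{i\Phi}{\cos\vartheta}e_\phi+\Phi'e_\vartheta\Big).
\]
So in $\Omega_\pm$ the equation reads
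\begin{equation}\label{ode}
b_\pm(\cos\vartheta\,\Phi')'+\cos\vartheta\,d_\pm(\nu,\vartheta)\Phi=0,
\end{equation}
where
\[
d_\pm(\nu,\vartheta)=\Big((\nu+1)e_r+\frac{ie_\phi}{\cos\vartheta}\Big)\cdot A|_{\Omega_\pm}\Big(\nu e_r+\frac{ie_\phi}{\cos\vartheta}\Big).
\]
Let $d(\nu)=d_+(\nu,0)+d_-(\nu,0)$. For the limiting values $(a_+,b_+)=(0,1)$ and $(a_-,b_-)=(0,i)$, and with $\gamma^2=1/8$, we compute
\begin{align*}
(1+\gamma^2)d(\nu)&=(\nu+1+i\gamma)(\nu+i\gamma)+i(\nu+1-i\gamma)(\nu-i\gamma)\\
&=(1+i)\big((\nu+\tfrac12+\gamma)^2-\tfrac12\big).
\end{align*}
This has the simple root $\nu=\gamma-\frac12=-s$. Let $D$ be an arbitrarily small open disc centered at $-s$. By Lemma \ref{pairs}, we can fix $\omega<\pi/2$ close to $\pi/2$ and profiles $\varrho_\pm$ so that $b_\pm\ne0$ and $d$ is a nonzero polynomial with a root in $D$.

In $\Omega_0$ we use the associated Legendre function
\[
Y_\nu(\vartheta)=\cos\vartheta\ {}_2F_1\Big(1-\nu,\nu+2;2;\frac{1-\sin\vartheta}2\Big).
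\]
It is entire in $\nu$, and $r^\nu e^{i\phi}Y_\nu(\vartheta)$ is smooth and harmonic off the closed negative $x_3$-axis. For $\nu=-s$ the series has positive coefficients. We may thus assume that $Y_\nu(0)\ne0$ on $\bar D$.

Define $\Phi_\pm(\vartheta)=Y_\nu(\pm\vartheta)$ for $\pm\vartheta\ge\epsilon$. Continue it to $0\le\pm\vartheta\le\epsilon$ by solving \eqref{ode} with the transmission conditions
\[
\Phi_\pm(\pm\epsilon)=Y_\nu(\epsilon),\qquad b_\pm\Phi_\pm'(\pm\epsilon)=\pm\epsilon^2Y_\nu'(\epsilon).
\]
The result is holomorphic in $\nu$. Integrating \eqref{ode}, we find that $\Phi_\pm=Y_\nu(0)+O(\epsilon)$ in the layer, and that
\[
b_\pm\Phi_\pm'(0)=\pm\epsilon\,d_\pm(\nu,0)Y_\nu(0)+O(\epsilon^2),
\]
uniformly on $\bar D$. Consequently
\[
\frac1\epsilon\Big(\frac{b_+\Phi_+'(0)}{\Phi_+(0)}-\frac{b_-\Phi_-'(0)}{\Phi_-(0)}\Big)\longrightarrow d(\nu)\quad\text{uniformly on }\bar D\text{ as }\epsilon\to0 .
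\]
By Hurwitz's theorem, for small $\epsilon$ the left side vanishes at some $\nu\in D$. For this $\nu$, set $\Phi=\Phi_\pm/\Phi_\pm(0)$ on $\pm\vartheta\ge0$. Then $P$ and its normal flux are continuous across all three interfaces. The equation also holds across the origin, because $|\nabla P|\lesssim r^{\re\nu-1}$ and $\re\nu>-1$.
\end{proof}

\subsection{Proof of Proposition \ref{eigen}}
Since $p(1+s)>3$, we can apply Lemma \ref{singular} so that $\beta=-\re\nu$ satisfies
\begin{equation}\label{beta}
0.14<\beta<0.15,\qquad p(1+\beta)>3 .
\end{equation}
Put $J=-A\nabla P$, so that $\divg J=0$.

\emph{Step 1: the density.} For each $j\ge0$, cut $\Omega_\pm\cap\{2^j<|x|<2^{j+1}\}$ into cells by a cubic grid of mesh $2^{2j/3}$. Let $\Gamma$ be the union of $\bar B_1$ and all cell boundaries, and let $\Sigma=\{x:\dist(x,\Gamma)\le3\}$. The $j$-th shell meets $O(2^{j/3})$ grid planes, so
\begin{equation}\label{badset}
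|\Sigma\cap B_{2^j}|\lesssim2^{7j/3}.
\end{equation}
Let $\zeta\ge0$ be a radial mollifier supported in $B_1$. For a cell $Q$, let
\[
\chi_Q=\zeta*1_{\{x\in Q:\ \dist(x,\Gamma)>2\}} .
\]
This function is supported in $Q$ and equals $1$ on $Q\setminus\Sigma$. Choose $x_Q\in Q$. If $Q\subset\Omega_\pm$, put $n_Q=n_\pm(x_Q)$ and $\xi_Q=-\nabla P(x_Q)$, and let $\varrho_Q,F_Q,G_Q$ be the functions associated with $\varrho_\pm$. Define
\[
\rho_0=\epsilon^{-2}+\sum_Q\chi_Q\big(\varrho_Q(x\cdot n_Q)-\epsilon^{-2}\big).
\]
Then $\rho_0\in C_b^\infty$, and \eqref{bounds} holds for some $m>0$.

\emph{Step 2: an approximate solution.} Following \eqref{layer}, set
\begin{align*}
V_1&=\zeta*J+\sum_Q\curl\big(\chi_QF_Q(x\cdot n_Q)\,\xi_Q\times n_Q\big),\\
\Pi_1&=\lambda\,\zeta*P+\lambda\sum_Q\chi_Q(\xi_Q\cdot n_Q)G_Q(x\cdot n_Q),\\
f&=\lambda\rho_0V_1-\Delta V_1+\nabla\Pi_1 .
\end{align*}
These functions are smooth, $\divg V_1=0$, and $|V_1|+|f|\lesssim(1+|x|)^{-1-\beta}$. In $\Omega_0\setminus\Sigma$, the mean value property gives $V_1=J$ and $f=0$. By \eqref{beta} and the homogeneity of $J$,
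\begin{equation}\label{V1}
V_1\in L^p,\qquad V_1\notin L^{5/2}.
\end{equation}

In $Q\setminus\Sigma$, the pair $(V_1,\nabla\Pi_1)$ differs from the exact solution of \eqref{layereq} with $(n,\xi)=(n_Q,\xi_Q)$ by
\[
\big(\zeta*J-J(x_Q),\ \lambda(\zeta*\nabla P-\nabla P(x_Q))\big).
\]
The fields $J$ and $\nabla P$ are smooth and homogeneous on $\overline{\Omega_\pm}\setminus\{0\}$. So this difference is $O(|x|^{-2-\beta}|x|^{2/3})$, and $\Delta(\zeta*J)=O(|x|^{-3-\beta})$ there. Altogether,
\[
|f|\lesssim(1+|x|)^{-1-\beta}\big((1+|x|)^{-1/3}+1_\Sigma\big).
\]
Let $f_j$ be the restriction of $f$ to $\{2^j\le1+|x|<2^{j+1}\}$. By \eqref{badset}, $\|f_j\|_q\lesssim2^{j(7/(3q)-1-\beta)}$ for $q\ge2$. Since $7/(3p_*)<0.9$ and $\beta>0.14$, we get
\[
\|f_j\|_2\lesssim2^{0.03j},\qquad\|f_j\|_{p_*}\lesssim2^{-0.2j}.
\]

\emph{Step 3: the correction.} Let $\mathcal R_\lambda$ be the solution operator of \eqref{res} for the density $\rho_0$. Its $L^2$ bound and \eqref{resinf} give $\|\mathcal R_\lambda f_j\|_2\lesssim2^{0.03j}$ and $\|\mathcal R_\lambda f_j\|_\infty\lesssim2^{-0.2j}$. Hence
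\[
\|\mathcal R_\lambda f_j\|_{5/2}\le\|\mathcal R_\lambda f_j\|_2^{4/5}\|\mathcal R_\lambda f_j\|_\infty^{1/5}\lesssim2^{-0.016j}.
\]
So $V_2=\sum_j\mathcal R_\lambda f_j$ converges in $L^{5/2}\cap L^\infty$. By \eqref{V1}, $V=V_1-V_2$ is a nonzero divergence-free field in $L^p$. By construction, $\lambda\rho_0V-\Delta V$ is a gradient. Therefore $\Delta V=\lambda\mathcal P(\rho_0V)$ and $\nabla\Pi_V=-\lambda\mathcal Q(\rho_0V)$. As $\rho_0\in C_b^\infty$, induction gives $V,\nabla\Pi_V\in W^{k,p}$ for all $k$. \qed

\subsection{Proof of Theorem \ref{sharp}}
Let $\rho_0,\lambda,V$ be as in Proposition \ref{eigen}. Multiplying $V$ by $i$ if necessary, we assume that $\re V\ne0$. We now use weights with $\ell=1$, arbitrary $x_0$, and a fixed $\sigma\in(\frac32-\frac3p,\frac12)$. H\"older's inequality gives $\|f\|_w\lesssim\min\{\|f\|_2,\|f\|_p\}$. For Lipschitz densities, these weights can be used on bounded time intervals.

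\begin{lemma}\label{smoothmr}
Let $m\le\rho\le1/m$ and $\|v\|_\infty+\|\nabla\rho\|_\infty\le\Lambda$ on $I=(a,b)$, where $b-a\le T$. Every solution $z\in E_w(I)$ of \eqref{fwd} satisfies
\[
\sup_I\|z\|_{H^1_w}+\|z\|_{E_w(I)}\le C(\Lambda,T)\big(\|z(a)\|_{H^1_w}+\|f\|_{L^2(I;L^2_w)}\big).
\]
\end{lemma}
\begin{proof}
Since $\rho^{-1}\Delta z=-\curl(\rho^{-1}\curl z)+\nabla\rho^{-1}\times\curl z$, we have
\[
\divg(\rho^{-1}\nabla\Pi)=\divg\big(\rho^{-1}f-v\cdot\nabla z+\nabla\rho^{-1}\times\curl z\big).
\]
Lemma \ref{elliptic} gives $\|\nabla\Pi\|_w\lesssim\|f\|_w+\|\nabla z\|_w$. Thus $y=wz$ satisfies
\[
\|\rho\partial_ty-\Delta y\|_2\lesssim\|f\|_w+\|y\|_{H^1}.
\]
Multiply $\rho\partial_ty-\Delta y$ by $\partial_ty$ and apply Gronwall's lemma. This bounds $y$ in $L^\infty(H^1)$ and $\partial_ty$ in $L^2(L^2)$. The bound for $\Delta y$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(a)]
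Let $T\ge1$. Let $\delta_0>0$ be small, to be fixed independently of $T$, and put
\[
\delta(t)=\delta_0e^{(t-T)\re\lambda},\qquad u_L(t)=\delta_0\re\big(e^{\lambda(t-T)}V\big).
\]
Then $\rho_0\partial_tu_L-\Delta u_L$ is a gradient. Choose a real divergence-free $u_0\in C_c^\infty$ with
\[
\|u_0-u_L(0)\|_{W^{2,p}}\le\alpha\le\delta(0),
\]
where $\alpha$ will depend on $T$. Let $(\rho,u)$ be the smooth solution with data $(\rho_0,u_0)$. Suppose that $T'\le T$, $T'<T^*$, and
\begin{equation}\label{boot}
\|u\|_\infty\le1,\qquad\|\nabla\rho\|_\infty\le\|\nabla\rho_0\|_\infty+1\qquad\text{on }[0,T'].
\end{equation}
This holds for small $T'$ if $\delta_0$ is small. Except for $C_T$, the constants below are independent of $T,T',\delta_0,\alpha$ and $x_0$.

\emph{Step 1: comparison with the growing mode.} Let $D_t=\partial_t+u\cdot\nabla$. For a field $y$, let $\Theta[y]$ solve $D_t\Theta=-y\cdot\nabla\rho_0$ with $\Theta(0)=0$, and define the linear operator
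\[
\mathcal B[y]=-\Theta[y]\,\partial_tu_L-\rho\,y\cdot\nabla u_L .
\]
We have $\rho-\rho_0=\Theta[u]$. So $z=u-u_L$ solves \eqref{fwd} with $v=u$ and source $\mathcal B[u]=\mathcal B[u_L]+\mathcal B[z]$. The flow preserves volume, and $V\in W^{1,4}\cap W^{1,\infty}$. Hence $\|\Theta[u_L](t)\|_4\lesssim\delta(t)$, and
\[
\|\mathcal B[u_L](t)\|_2\lesssim\delta(t)^2,\qquad\|\mathcal B[y](t)\|_2\lesssim\delta(t)\Big(\|y(t)\|_2+\int_0^t\|y\|_2\Big).
\]
Particles move by at most $T$, so the second bound also holds in $L^2_w$ with a constant $C_T$.

Let $z_1\in H^1(0,T';L^2)\cap L^2(0,T';H^2)$ solve \eqref{fwd} with source $\mathcal B[u_L]+\mathcal B[z_1]$ and $z_1(0)=0$. This linear problem has smooth bounded coefficients and is solved by the usual $H^1$ energy method. Its $L^2$ energy inequality shows that $N=\sup_t\|z_1(t)\|_2/\delta(t)^2$ satisfies $N\lesssim1+\delta_0N$. Thus $\|z_1(t)\|_2\lesssim\delta(t)^2$ if $\delta_0$ is small.

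The remainder $z_2=z-z_1\in E_w((0,T'))$ solves \eqref{fwd} with source $\mathcal B[z_2]$, and $\|z_2(0)\|_{H^1_w}\lesssim\alpha$. Lemma \ref{smoothmr} and Gronwall's lemma give $\|z_2(t)\|_w\le C_T\alpha$. We choose $\alpha$ so that $C_T\alpha\le\delta(0)^2$. Then
\begin{equation}\label{close}
\|u(t)-u_L(t)\|_w\lesssim\delta(t)^2,\qquad\|u(t)\|_w\lesssim\delta(t),\qquad0\le t\le T' .
\end{equation}

\emph{Step 2: improvement of \eqref{boot}.} Fix $t\le T'$. The field $u$ solves \eqref{fwd} with zero source, and $\partial_ku$ solves it with source
\[
-\partial_k\rho\,\partial_tu-\partial_k(\rho u)\cdot\nabla u .
\]
The Gagliardo-Nirenberg inequality on unit balls gives $\||\nabla u|^2\|_w\lesssim\|u\|_\infty\|u\|_{H^2_w}$. So the $L^2_w$ norm of this source is at most $C(\|\partial_tu\|_w+\|u\|_{H^2_w})$.

Apply Lemma \ref{smoothmr} first to $u$ and then to $\partial_ku$. If $t>3$, we work on $(t-3,t)$ with cutoffs in time and use \eqref{close}. If $t\le3$, we work on $(0,t)$ and use $\|u_0\|_{H^2_w}\lesssim\delta(0)$. In both cases,
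\[
\|u(t)\|_{H^2_w}+\|u\|_{L^2((t-1)_+,t;H^3_w)}\lesssim\delta(t).
\]
Since $x_0$ is arbitrary, $\|u(t)\|_\infty\lesssim\delta_0$. During a unit time interval a trajectory stays in a unit ball. Summing a geometric series, we get $\int_0^{T'}|\nabla u(t,X(t))|\,dt\lesssim\delta_0$ along every trajectory $X$. Hence $\|\nabla\rho\|_\infty\le e^{C\delta_0}\|\nabla\rho_0\|_\infty$.

For small $\delta_0$, both inequalities in \eqref{boot} are strictly improved. By continuity and Lemma \ref{local}, $T^*>T$, and \eqref{close} holds on $[0,T]$.

\emph{Step 3: conclusion.} Choose a real field $g\in\mathscr S$ with $\int g\cdot\re V=3$, whose Fourier transform has compact support away from the origin. By \eqref{close}, there is $\tau_0\in(0,1)$, independent of $T$, such that for small $\delta_0$
\begin{equation}\label{lower}
\int g\cdot u(t)\,dx\ge2\delta_0-C\delta_0^2\ge\delta_0,\qquad T-\tau_0\le t\le T .
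\end{equation}
The left side is bounded by a constant times each of $\|u(t)\|_{\dot B^{-1}_{\infty,\infty}}$, $\|u(t)\|_\infty$ and $\|\nabla u(t)\|_\infty$. On the other hand,
\[
\|u_0\|_{\dot B^{3/p-1}_{p,1}}+\|u_0\|_3\lesssim\|u_0\|_{W^{2,p}}\lesssim e^{-T\re\lambda}.
\]
Taking $T=t_n=n$ proves (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(b)]
Fix $n$, and let $(\rho,u)$ be the smooth solution on $[0,n]$ found above. Let $\rho_0'$ be any density that satisfies \eqref{bounds} and equals $\rho_0$ on $\{1/R<|x|<R\}$. Let $(\rho',u')$ be the $H^1$ solution with data $(\rho_0',u_{0,n})$.

The difference $z=u'-u$ solves \eqref{fwd} with coefficients $(\rho',u')$ and source $-(\rho'-\rho)\dot u-\rho'z\cdot\nabla u$. Write $\rho'-\rho=\theta_1+\theta_2$, where $\theta_1$ is $\rho_0'-\rho_0$ transported by $u'$. Since $\rho$ is Lipschitz, $\|\theta_2(t)\|_2\le C_n\int_0^t\|z\|_2$. As long as $t\le n$ and $\|z\|_{H^1}\le1$ on $[0,t]$, the $H^1$ energy estimate and Gronwall's lemma give
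\begin{equation}\label{stab}
\sup_{[0,t]}\|z\|_{H^1}+\|z\|_{L^2(0,t;H^2)}\le C_n\|\theta_1\dot u\|_{L^2(0,t;L^2)} .
\end{equation}
The right side is bounded, since $|\theta_1|\le1/m$. So the flow of $u'$ moves points by at most a constant $C_n'$ independent of $R$. It follows that $\theta_1(t)$ vanishes outside the union of $\{|x|\ge R-C_n'\}$ and a set of volume $|B_{1/R}|$. The right side of \eqref{stab} therefore tends to zero as $R\to\infty$, uniformly in $\rho_0'$. For some $R=R_n$, every such $u'$ thus exists on $[0,n]$ and satisfies \eqref{lower} with lower bound $\delta_0/2$.

Choose $L_n\to\infty$ so fast that $t_n:=n/L_n^2\to0$ and the annuli $\{1/R_n<L_n|x|<R_n\}$ are disjoint subsets of $B_1$. Define a density equal to $\rho_0(L_nx)$ on the $n$-th annulus and to $1$ elsewhere. Take the initial velocities $L_nu_{0,n}(L_nx)$. After rescaling by $L_n$, the $n$-th solution is one of the solutions $u'$ above. The norms of the data and the three quantities in \eqref{growth} are scale invariant up to absolute constants, so (b) follows.
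\end{proof}

\end{document}
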